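\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\Sol}{\mathrm{Sol}}
\newcommand{\Map}{\mathrm{Map}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cV}{\mathcal V}
\newcommand{\hP}{\hat\Phi}
\newcommand{\step}[1]{\par\smallskip\noindent\textbf{#1}}

\title{An Atiyah--Jones Theorem for Monopoles on\\ Asymptotically Cylindrical $3$-Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

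\begin{document}
\maketitle

\begin{abstract}
We determine the topology of the $\SU(2)$-monopole moduli space, in a range of degrees growing with the charge, on every $3$-manifold $M$ with vanishing first and second Betti numbers whose end is asymptotically cylindrical or Euclidean. For each charge $k\ge1$ and all sufficiently large masses, the framed moduli space is a smooth manifold, and its natural map to $\Map_*(M\cup\{\infty\},B\SU(2))$ is $k$-connected.

On $\R^3$ this follows from the description of monopoles by rational maps. We reduce the general case to that one, with no loss in the range, by cutting $M$ along discs and annuli.
\end{abstract}

\tableofcontents

\section{Introduction}

Atiyah and Jones \cite{AJ} conjectured that, as the charge grows, the instanton moduli space captures more and more of the topology of the space of all connections modulo gauge. This was proved for $S^4$ in \cite{BHMM}. In this paper, we prove the corresponding statement for monopoles on a large class of $3$-manifolds.

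\begin{definition}[Monopoles]
Let $A$ be a connection on the trivial $\SU(2)$-bundle over an oriented Riemannian $3$-manifold, and let $\Phi$ be an $\mathfrak{su}(2)$-valued function. The pair $c=(A,\Phi)$ is a \emph{monopole} if $*F_A=d_A\Phi$.
\end{definition}

On $\R^3$, monopoles of charge $k$ correspond to rational maps of degree $k$ (\cite{Do,Ja}). By a theorem of Segal \cite{Se}, these approximate all continuous maps $S^2\to S^2$ up to dimension $k$, and Taubes \cite{T2} showed that the continuous maps model the configuration space. This gives the Atiyah--Jones property for $\R^3$; see also \cite{T3,BM}.

On a general $3$-manifold there is no such holomorphic description. The work of Braam \cite{Br}, Floer \cite{Fl}, Kottke \cite{Ko}, Oliveira \cite{Ol}, Esfahani \cite{Es} and Fadel--Oliveira \cite{FO,Fa} concerns existence, dimension, ends and large mass limits. Wang and Kimura \cite{WK} constructed monopoles of large mass on asymptotically cylindrical manifolds with $b^1=b^2=0$, with the aim of studying the moduli space. Their gluing construction reaches only well separated monopoles. To our knowledge, it was not even known whether the moduli space is connected.

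\begin{definition}[The Manifolds]
Throughout, $(M,g)$ is a complete connected oriented $3$-manifold with $b^1(M)=b^2(M)=0$, of one of two types.
\begin{itemize}
\item[(C)] Outside a compact set, $M=(1,\infty)_\rho\times\Sigma$, and $g-(d\rho^2+g_\Sigma)$ and all its derivatives are $O(e^{-\delta\rho})$ for some $\delta>0$.
\item[(E)] Outside a compact set, $M$ is isometric to the exterior of a ball in $\R^3$. Here $\rho=|x|$, and $\Sigma$ is the unit sphere.
\end{itemize}
Then $\Sigma\cong S^2$, and $Y=M\cup\{\infty\}$ is a rational homology sphere. Every rational homology sphere occurs.
\end{definition}

A configuration has \emph{charge} $k$ and \emph{mass} $m$ if it approaches the abelian solution with $|\Phi|=m+4\pi k\rho/\vol(\Sigma)$ in case (C), or $|\Phi|=m-k/\rho$ in case (E). The rate is specified in Subsection~\ref{ss:conf}. Let $\mathcal B_{k,m}$ be the space of these configurations modulo gauge transformations tending to $1$ at infinity, and let $\cM_{k,m}\subset\mathcal B_{k,m}$ be the framed moduli space of monopoles.

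\begin{theorem}[Atiyah--Jones Theorem for Monopoles]\label{main}
For every $k\ge1$ there is $m_0$ such that the following hold for $m\ge m_0$.
\begin{enumerate}
\item[(1)] $\cM_{k,m}$ is a nonempty smooth manifold. Its weak homotopy type does not depend on $m$. After increasing $m_0$, it is also unchanged by any given compactly supported change of the metric.
\item[(2)] The inclusion
\[
\cM_{k,m}\longrightarrow\mathcal B_{k,m}\simeq\Map_*(Y,B\SU(2))
\]
is $k$-connected. In particular, on homotopy groups and on integral homology groups it is bijective in degrees less than $k$ and surjective in degree $k$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor}
For $m\ge m_0$, the moduli space $\cM_{k,m}$ is connected, and $\pi_j(\cM_{k,m})\cong[S^{j-1}\wedge Y,S^3]$ for $1\le j<k$. In particular:
\begin{enumerate}
\item[(1)] $\pi_1(\cM_{k,m})\cong\Z$ if $k\ge2$.
\item[(2)] $\pi_2(\cM_{k,m})$ is an extension of $H_1(Y;\Z)$ by $\Z/2$ if $k\ge3$.
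\item[(3)] If $Y$ is an integral homology sphere, then $\pi_j(\cM_{k,m})\cong\pi_{j+2}(S^3)$ for $1\le j<k$.
\end{enumerate}
\end{corollary}

\begin{remark}
The range is the same as Segal's, whatever $Y$ is. The threshold $m_0$ depends on $k$, and the theorem says nothing about smaller masses or about manifolds with nonzero Betti numbers.
\end{remark}

The paper is organized as follows.
\begin{itemize}
\item In Section~\ref{s:mass}, we prove estimates that are uniform over the whole moduli space, including monopoles that collide or move far along the end. They allow us to continue any compact family of monopoles to infinite mass.
\item In Section~\ref{s:fam}, we define a space of asymptotic monopoles on an open $3$-manifold, which can be cut and pasted. We compute its connectivity for a ball.
\item In Section~\ref{s:cut}, we show that this connectivity survives the attachment of handles, and we deduce Theorem~\ref{main}.
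\end{itemize}

The main difficulty is that monopoles are not compactly supported objects. Each one emits an abelian flux, which twists the phases of all the others. So the local-to-global principle of Kupers and Miller \cite{KM} for homological stability of labelled configuration spaces does not apply directly. We use the older idea of resolving a space of particles by the hypersurfaces that miss them (\cite{Mc,Se}), and we index each cut by the flux through it. An induction on this flux gives the result on homotopy groups.

\section{Preliminaries}

\subsection{Deformation Operators}

We normalize the metric on $\mathfrak{su}(2)$ so that $|[X,X']|=|X||X'|$ for orthogonal $X,X'$. We write $\nabla$ for the covariant derivative, $\Vert\cdot\Vert$ for the $L^2$-norm, and $\Delta$ for the trace of the Hessian. Where $\Phi\ne0$, we put $\hP=\Phi/|\Phi|$ and write $\psi^\perp$ for the component of $\psi$ orthogonal to $\Phi$.

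For $\psi=(a,\varphi)$, the \emph{error} $e(c)=*F_A-\nabla\Phi$ satisfies
\[
e(c+\psi)=e(c)+d_2\psi+Q(\psi,\psi),
\]
where $d_2\psi=*d_Aa-\nabla\varphi-[a,\Phi]$ and $Q(\psi,\psi)=\frac12*[a\wedge a]-[a,\varphi]$. The operator $D\psi=(d_2\psi,-d_A^*a+[\Phi,\varphi])$ is elliptic. By the Weitzenb\"ock formulas (see \cite[\S2.1]{WK}), for compactly supported $\psi$, both $\Vert D\psi\Vert^2$ and $\Vert D^*\psi\Vert^2$ have the form
\begin{equation}\label{weitz}
\Vert\nabla\psi\Vert^2+\Vert[\Phi,\psi]\Vert^2+O\Big(\int(|F_A|+|\nabla\Phi|)\,|[\psi,\psi]|+|\mathrm{Ric}|\,|\psi|^2\Big).
\end{equation}
Here $[\psi,\psi']$ stands for all brackets of components, so that
\begin{equation}\label{br}
|[\psi,\psi']|\le C(|\psi||\psi'^\perp|+|\psi^\perp||\psi'|).
\end{equation}
For $D^*$ at a monopole on $\R^3$, the last term of \eqref{weitz} is absent.

\subsection{Configuration Spaces}\label{ss:conf}

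Extend $\rho$ to a smooth function $\rho\ge1$ on $M$. Let $\mu_1$ be the first nonzero eigenvalue of $\Sigma$, fix $0<\beta<\frac12\min\{\delta,\sqrt{\mu_1}\}$, and put
\begin{align*}
\text{(C)}&\qquad \ell=4\pi k\rho/\vol(\Sigma),\quad w=w'=e^{\beta\rho};\\
\text{(E)}&\qquad \ell=-k/\rho,\quad w=\rho,\quad w'=1.
\end{align*}
Fix $\nu_\infty:\Sigma\to S^2\subset\mathfrak{su}(2)$ of degree $k$, and a connection $A_\infty$ on $\Sigma$ with constant curvature for which $\nu_\infty$ is parallel. Pull both back to the end, and extend them to $M$, allowing $\nu_\infty$ to vanish in the interior. The \emph{background} is $c^\infty_m=(A_\infty,(m+\ell)\nu_\infty)$. For a configuration $c$, define
\[
\Vert\psi\Vert_c^2=\Vert w\nabla\psi\Vert^2+\Vert w[\Phi,\psi]\Vert^2+\Vert w'\psi\Vert^2 .
\]
The Sobolev and Kato inequalities give $\Vert w\psi\Vert_{L^6}\le C\Vert\psi\Vert_c$.

\begin{lemma}\label{quad}
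If $|\Phi|\ge m/4$ outside a set of volume at most $C_0m^{-3}$, then $\Vert w[\psi,\psi']\Vert\le Cm^{-1/2}\Vert\psi\Vert_c\Vert\psi'\Vert_c$, where $C$ depends only on $C_0$ and $M$.
\end{lemma}
\begin{proof}
On the exceptional set, use H\"older's inequality and the $L^6$-bound. Elsewhere, use \eqref{br} and $\Vert\psi^\perp\Vert_{L^3}\le\Vert\psi^\perp\Vert^{1/2}\Vert\psi\Vert_{L^6}^{1/2}\le Cm^{-1/2}\Vert\psi\Vert_c$.
\end{proof}

Let $\cC_m$ be the affine space of smooth configurations $c_m^\infty+\psi$ with $\Vert\psi\Vert_{c^\infty_m}<\infty$. We topologize it by this norm together with $C^\infty_{loc}$-convergence. By Lemma~\ref{quad}, the norms $\Vert\cdot\Vert_c$ for $c\in\cC_m$ are all equivalent. Let $\Sol(g,m)\subset\cC_m$ be the set of monopoles. In case (C), these are the decay rates of the solutions in \cite{WK}.

Let $\mathcal G_0$ be the group of gauge transformations that preserve $\cC_m$ and tend to $1$ at infinity. Then $\mathcal B_{k,m}=\cC_m/\mathcal G_0$ and $\cM_{k,m}=\Sol(g,m)/\mathcal G_0$. The action is free, and the usual slice theorem (\cite[\S4.2]{DK}) makes both quotient maps principal bundles. Since $\cC_m$ is contractible and $\mathcal G_0\simeq\Map_*(Y,\SU(2))$, we have $\mathcal B_{k,m}\simeq\Map_*(Y,B\SU(2))$. The homotopy fibre of the inclusion of $\cM_{k,m}$ is $\Sol(g,m)$. Thus
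\begin{equation}\label{goal}
\text{Theorem~\ref{main}(2) says that $\Sol(g,m)$ is $(k-1)$-connected.}
\end{equation}

\subsection{Model Problems}

Let $D_0(a,\varphi)=(*da-d\varphi,-d^*a)$ act on real-valued pairs. Fix a smooth compactly supported function $\kappa\ge0$, not identically zero.

\begin{lemma}\label{abel}
Every real-valued pair $f$ can be written as $D_0\zeta+\lambda(0,\kappa)$ with $\lambda\in\R$ and $\Vert w\nabla\zeta\Vert+\Vert w'\zeta\Vert+|\lambda|\le C\Vert wf\Vert$.
\end{lemma}
\begin{proof}
The weights are not critical, so $D_0$ is Fredholm by \cite{LM}. In case (C), its cokernel is spanned by $(0,1)$ (\cite[\S5.2.2]{WK}). In case (E), an element $(\alpha,u)$ of the cokernel is $O(\rho^{-1})$. The function $u$ is harmonic, so it vanishes. Then $\alpha$ is the differential of a harmonic function with a limit at infinity, so $\alpha=0$.
\end{proof}

We use the following facts from \cite[Ch.~IV]{JT}. A monopole of finite energy on $\R^3$ has a mass $m$ and an integer charge $j\ge0$, with $|\Phi|=m-j/|x|+O(|x|^{-2})$ and $\Vert\nabla\Phi\Vert^2=4\pi jm$. Its curvature is $O(|x|^{-2})$, and $\nabla\hP$ decays exponentially. If $j>0$, then $\Phi$ has a zero.

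\begin{lemma}[cf.\ \cite{T1}]\label{R3}
At a monopole of mass one on $\R^3$, the operator $D$ has a bounded right inverse from $L^2$ to the completion of $C_c^\infty$ in the norm $\Vert\nabla\psi\Vert+\Vert[\Phi,\psi]\Vert$.
\end{lemma}
\begin{proof}
Since $F_A\in L^3$, the last term of \eqref{weitz} is compact by \eqref{br}. So $D$ has closed range. If $u\in L^2$ and $D^*u=0$, then $\nabla u=0$ by \eqref{weitz}, and hence $u=0$.
\end{proof}

\begin{theorem}[{\cite{Se,Ja}}]\label{segal}
On Euclidean $\R^3$, the space $\Sol(g,m)$ is $(k-1)$-connected.
\end{theorem}

We recall why this is a restatement of the cited results. Let $\mathrm{Rat}_k$ be the space of all rational maps $S^2\to S^2$ of degree $k$. Segal proved that $\mathrm{Rat}_k\to\Map_k(S^2,S^2)$ is $k$-connected. Jarvis identified $\mathrm{Rat}_k$ with the space of monopoles modulo the contractible group of gauge transformations equal to $1$ at the origin. The rational map assigns to each ray the line of decaying solutions of $(\nabla_r-i\Phi)s=0$, evaluated at the origin.

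Evaluating on a large sphere instead deforms this map, on any compact family, into $\hP$. So the homotopy fibre of Segal's inclusion is the space of monopoles with $\hP=\nu_\infty$ near infinity. Fixing the remaining $\mathrm U(1)$ gauge freedom on the end identifies this space with $\Sol(g,m)$ up to weak equivalence.

\section{Monopoles of Large Mass}\label{s:mass}

In this section, we fix $k$ and a $C^\infty$-compact convex set $\cK$ of metrics that agree with $g$ outside a fixed compact set. Constants are uniform over $\cK$ and independent of the mass.

\subsection{Concentration}

For $c\in\cC_m$, let the \emph{local mass} $h(x)$ be the average of $|\Phi|$ against a fixed smooth probability kernel supported in $\{\dist(x,y)\le1\}$. The \emph{core} of $c$ is $K(c)=\{|\Phi|\le h/2\}$. Put
\[
\varphi_*=\chi(|\Phi|/h)\,\hP,\qquad w_*=\max_{K(c)}w,
\]
where $\chi$ is a smooth function equal to $0$ near $0$ and to $1$ on $[\frac12,\infty)$. The \emph{rescaling} of $(g,c)$ at $x$ is $(h(x)^2g,A,\Phi/h(x))$.

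\begin{definition}\label{conc}
A sequence $(g_n,c_n)\in\cK\times\cC_{m_n}$ with $m_n\to\infty$ \emph{concentrates} if $h_n\ge m_n/2$, $|\nabla h_n|=o(h_n)$, and there are points $x_n^1,\dots,x_n^r$ with the following properties.
\begin{enumerate}
\item[(1)] The rescalings at $x_n^i$ converge in $C^\infty_{loc}$, up to gauge, to a monopole on $\R^3$ of mass one and charge $k_i\ge1$. The rescaled distances between the points tend to infinity.
\item[(2)] Let $\Omega_n(R)$ be the complement of the balls of radius $R/h_n(x_n^i)$ about the $x_n^i$. For every $j$,
\[
\sup_{\Omega_n(R)}\Big(\Big|\frac{|\Phi|}{h}-1\Big|+\frac{|\nabla^jF_A|+|\nabla^{j+1}\Phi|}{h^{2+j}}\Big)+\Vert\nabla\hP\Vert_{L^3(\Omega_n(R))}
\]
tends to zero when first $n\to\infty$ and then $R\to\infty$.
\end{enumerate}
\end{definition}

On asymptotically conical manifolds, closely related results are proved in \cite{FO,Fa}. We need a version that also follows monopoles escaping along a cylindrical end.

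\begin{proposition}\label{apriori}
Every sequence of monopoles with $m_n\to\infty$ has a concentrating subsequence, and $\sum k_i=k$. Moreover, the following hold for every monopole of sufficiently large mass.
\begin{enumerate}
\item[(1)] $|\nabla^{j+1}\Phi|\le C_jh^{2+j}$, and $\{|\Phi|\le\frac34h\}$ lies within distance $C/m$ of $K(c)$.
\item[(2)] Where $d=\dist(\cdot,K(c))\ge r>0$, we have $|\nabla^{j+1}\hP|\le C_{j,r}e^{-md/C}$. Also $\Vert w\nabla\varphi_*\Vert\le Cw_*m^{-1/2}$, and the $L^2$-norm of $F_A$ on a fixed compact set is at most $Cw_*m^{1/2}$.
\item[(3)] If $K(c)$ lies in a fixed compact set, then $|\Phi|-m-\ell$ and its derivatives are uniformly bounded on $\{d\ge r\}$. On the end, the $j$-th derivative is uniformly $O(e^{-2\beta\rho})$ in case (C) and $O(\rho^{-2-j})$ in case (E).
\item[(4)] On a compact family of monopoles, the cores lie in a compact set, and $\hP\to\nu_\infty$ uniformly at infinity.
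\end{enumerate}
\end{proposition}

\begin{proof}
\step{(a) The Green representation.} Since $\nabla^*\nabla\Phi=0$, the distribution $\mu=\Delta|\Phi|$ is a nonnegative measure. It equals $|\Phi||\nabla\hP|^2$ where $\Phi\neq0$. We have $w'(|\Phi|-m-\ell)\in L^2$. Testing $\mu$ against cut-off functions, and against cut-offs of the Green function, gives $\mu(M)=4\pi k$ and
\begin{equation}\label{green}
\begin{gathered}
|\Phi|(x)=m+\int G(x,y)\,d\mu(y),\\
G(x,y)=\Gamma(x,y)-\frac1{4\pi\,\dist(x,y)}+O(1).
\end{gathered}
\end{equation}
Here $\Gamma=\max\{\rho(x),\rho(y)\}/\vol(\Sigma)$ in case (C), $\Gamma=0$ in case (E), and $G$ is normalized by $G-\Gamma\to0$ as $y\to\infty$. The expansion is uniform, by comparison with the Green function of the model end.

The function $h_0=m+\int\Gamma\,d\mu\ge m$ is uniformly Lipschitz. Hence $h=h_0+O(1)$, the derivatives of $h$ are bounded, and $|\Phi|\le h+C$.

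\step{(b) Limits.} The identity $\Delta|\Phi|^2=2|\nabla\Phi|^2$ gives $\int_{B_r(x)}|\nabla\Phi|^2\le Crh(x)^2$ for $r\le1$. By Uhlenbeck's theorem \cite{Uh} and elliptic regularity, the rescalings at any sequence of points subconverge to a solution on $\R^3$. By \eqref{green}, the limit satisfies
\[
|\Phi_\infty|(x)=1-\int\frac{d\mu_\infty(y)}{4\pi|x-y|},
\]
where $\mu_\infty$ is the vague limit of the rescaled measures. Testing $\Delta(|\Phi_\infty|^2-1)=2|\nabla\Phi_\infty|^2$ against cut-off functions shows that its energy is finite. So it has mass one, and $\mu_\infty(\R^3)$ is $4\pi$ times its charge.

\step{(c) Concentration.} Choose, along a subsequence, a maximal collection of mutually diverging sequences $x^i_n$ whose limits have positive charge. There are at most $k$ of them. By maximality, any sequence of points diverging from all of them has a limit of charge zero. This gives the pointwise part of Definition~\ref{conc}(2). The $L^3$-part follows from
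\[
\int_{\Omega_n(R)}|\nabla\hP|^3\le4\pi k\sup_{\Omega_n(R)}\frac{|\nabla\hP|}{|\Phi|}.
\]
Statement (1) follows by contradiction.

\step{(d) Decay.} We follow \cite[Ch.~IV]{JT}. Put $v=\nabla\Phi$ and $y=[\Phi,v]$, so that $|y|=|\Phi|^2|\nabla\hP|$. The equation $\nabla^*\nabla v=[\Phi,[\Phi,v]]-\mathrm{Ric}(v)+O([v,v])$ and \eqref{br} give
\[
|\nabla^*\nabla y+|\Phi|^2y|\le\varepsilon(h^2|y|+h|\nabla y|)
\]
wherever $hd\ge R(\varepsilon)$, for large $m$. So $\Delta|y|^2\ge\frac12h^2|y|^2$ there. Since $|y|/h^3$ is bounded, it decays exponentially in the $h^2g$-distance from the core. Elliptic estimates then give the first claim of (2).

The second claim follows, because $\int|\nabla\hP|^2\le Cm^{-1}\mu(M)$ outside the core, while $|\nabla\varphi_*|\le Ch$ on the core, whose components have volume $O(h^{-3})$. For the third, test $\Delta(|\Phi|^2-h_0(x_0)^2)$ against a fixed cut-off function equal to $1$ at $x_0$, and use \eqref{green}. This bounds the local energy by $Ch_0(x_0)\le Cmw_*^2$. Statement (3) follows from \eqref{green} and the exponential decay of $\mu$.

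Finally, write $c=c_m^\infty+(a,\varphi)$. In a compact family, $(a,\varphi)$ has uniformly small $L^6$-norm far out. Together with (1), this confines the cores. Moreover, $\nabla_{A_\infty}\hP=\nabla\hP-[a,\hP]$ tends to zero in $L^6$ on unit balls, so Morrey's inequality gives (4). Comparing degrees of $\hP$ gives $\sum k_i=k$.
\end{proof}

\subsection{Solving the Bogomolny Equation}

Put $\hat D(\psi,\lambda)=D\psi+\lambda(0,\kappa\varphi_*)$. We call $(g,c)\in\cK\times\cC_m$ \emph{$C$-regular} if the conclusion of Lemma~\ref{quad} holds with constant $C$, and $\hat D$ has a right inverse $f\mapsto(\psi,\lambda)$ with $\Vert\psi\Vert_c+|\lambda|\le C\Vert wf\Vert$.

\begin{lemma}\label{lin}
In a concentrating sequence, all but finitely many terms are $C$-regular for some $C$.
\end{lemma}
\begin{proof}
Lemma~\ref{quad} applies. We construct the right inverse by patching, as in \cite{WK}, but in norms that are insensitive to collisions.

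Fix $\varepsilon>0$. Choose $R_0$ so that the quantity in Definition~\ref{conc}(2), with $j=0$, is less than $\varepsilon$ on $\Omega_n(R_0)$ for large $n$. For $R\gg R_0$, there is a logarithmic cut-off function $\chi_0$, supported in $\Omega_n(R_0)$ and equal to $1$ on $\Omega_n(R)$, with $\Vert d\chi_0\Vert_{L^3}\le\varepsilon$ and $|d\chi_0|\le\varepsilon h$. Write $f=f_0+\sum f_i$, where $f_0$ is supported in $\Omega_n(R)$ and $f_i$ in the $i$-th ball. We solve for each piece with error at most $C\varepsilon\Vert wf\Vert$, where $C$ does not depend on $\varepsilon$.

\step{(1) The cores.} Apply Lemma~\ref{R3} to $f_i$ at the $i$-th limit. Multiply the solution by a compactly supported cut-off function whose differential has $L^3$-norm at most $\varepsilon$, and transplant it to $M$. The $L^6$-bound controls the error. The relevant norms scale in the same way, and $w$ is almost constant on the support, so this works for large $n$.

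\step{(2) The longitudinal part.} Apply Lemma~\ref{abel} to $\langle f_0,\hP\rangle$, and take $(\chi_0\zeta\hP,\lambda)$. The error consists of a term bounded by $C(|d\chi_0|+\chi_0|\nabla\hP|)|\zeta|$ and the term $\lambda\kappa(\varphi_*-\chi_0\hP)$. The first is small by H\"older's inequality. The second is small because its support has volume tending to zero.

\step{(3) The transverse part.} On $\Omega_n(R_0)$, let $D_\perp$ be the compression of $D$ to pairs orthogonal to $\Phi$. On such pairs, $D-D_\perp=O(\varepsilon h)$. For any weight $\omega$ with $|d\log\omega|$ bounded, \eqref{weitz} gives
\[
\Vert\omega\nabla u\Vert+\Vert\omega hu\Vert\le C\Vert\omega D_\perp u\Vert
\]
for compactly supported transverse $u$ and large $n$. The same holds for $D_\perp^*$. Using the latter with $\omega=(wh)^{-1}$, the Riesz representation theorem gives $\psi$ with $D_\perp\psi=f_0^\perp$ and $\Vert wh\psi\Vert\le C\Vert wf\Vert$. Take $\chi_0\psi$. The error is $O(\varepsilon h|\psi|)$, and the displayed estimate with $\omega=w$ bounds $\Vert\chi_0\psi\Vert_c$.

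For small $\varepsilon$, a Neumann series now gives an exact right inverse.
\end{proof}

\begin{lemma}[Correction]\label{newton}
For each $C$ there is $\varepsilon>0$ with the following property. If $(g,c)$ is $C$-regular and $\Vert we(c)\Vert\le\varepsilon m^{1/2}$, then there is $\psi$ with $c+\psi\in\Sol(g,m)$ and $\Vert\psi\Vert_c\le2C\Vert we(c)\Vert$. It depends continuously on $(g,m,c)$.
\end{lemma}
\begin{proof}
The right inverse of $\hat D$ of least norm depends continuously on the data. Using it, solve
\begin{equation}\label{neweq}
\hat D(\psi,\lambda)+(Q(\psi,\psi)+e(c),0)=0
\end{equation}
by the contraction mapping theorem. The equation is elliptic and subcritical, so $\psi$ is smooth and depends continuously on the data in $C^\infty_{loc}$.
\end{proof}

\subsection{Continuation}

\begin{proposition}\label{cont}
There is $m_0$ with the following properties. Let $c_t\in\Sol(g_t,m_t)$ be a continuous family over a compact space, with $g_t\in\cK$ and $m_t\ge m_0$.
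\begin{enumerate}
\item[(1)] Let $(g'_t,m'_t)\in\cK\times[m_0,\infty)$ be continuous. Then $c_t$ extends to a continuous family of monopoles along the segments from $(g_t,\log m_t)$ to $(g'_t,\log m'_t)$, and the extension is constant on constant segments. It also extends along the rays $\{g_t\}\times[m_t,\infty)$.
\item[(2)] Suppose the initial cores lie in a compact set $K_0$. On any part of these paths where the mass is at least $m$, the core moves by at most $C(K_0)/m$ in Hausdorff distance.
\end{enumerate}
\end{proposition}
\begin{proof}
\step{(a) One step.} Let $c\in\Sol(g,m)$, and let $\eta=\Vert g'-g\Vert_{C^0}+|\log(m'/m)|$ be small. The configuration $c'=(A,\Phi+(m'-m)\varphi_*)$ lies in $\cC_{m'}$. By Proposition~\ref{apriori}(2), its error for the metric $g'$ satisfies
\[
\Vert we(c')\Vert\le C\eta w_*m^{1/2}.
\]
Any sequence of such pairs $(g',c')$ with $\eta\to0$ and $m\to\infty$ has a concentrating subsequence. By Lemma~\ref{lin}, these pairs are therefore uniformly regular for small $\eta$ and large $m$. So Lemma~\ref{newton} corrects $c'$ whenever $\eta w_*$ is less than a fixed constant. We iterate this step, and it remains to control the cores.

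\step{(b) Motion of the cores.} Let $\rho_*$ be the maximum of $\rho$ on $K(c)$. Let $\tilde c$ be obtained from $c$ by steps of total length $\eta\le\varepsilon_1$, during which the cores stay in $\{\rho\le\rho_*+1\}$. Then $\tilde\Phi-\Phi=\Phi_1+\Phi_2$, where
\[
\sup|\Phi_1|\le C\eta m,\qquad\Vert w\Phi_2\Vert_{L^6}\le C\eta w_*m^{1/2}.
\]
Both $|\Phi|$ and $|\tilde\Phi|$ are locally $Ch^2$-Lipschitz. So if $\varepsilon_1$ is a small fixed constant, the ratio $|\Phi|/h$ changes by less than $\frac14$ at each point $x$ with $\eta w_*\le\varepsilon_1w(x)$. By Proposition~\ref{apriori}(1), such a point of either core lies within $C/m$ of the other core.

Apply this first to points with $\rho\ge\rho_*$. It shows that $\rho_*$ grows by at most $C/m$ over length $\varepsilon_1$, which also justifies the assumption on the cores step by step. Summing a geometric series, $\rho_*$ grows by at most $C/m_0\le1$ along the whole path. Hence a step size depending only on $K_0$ works throughout, and this proves (1). Applying the same estimate with $\eta=\varepsilon_1/w_*$ proves (2).
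\end{proof}

\section{Asymptotic Monopoles}\label{s:fam}

\subsection{Families}

Let $V$ be an oriented $3$-manifold without boundary, and let $T$ be a compact polyhedron. We consider metrics $g_t$ and configurations $c_{t,m}$ on $V$, defined for $t\in T$ and all large $m$, and continuous in $C^\infty_{loc}$. Two such objects are identified if they agree for large $m$.

A section $u=u_{t,m}$ is \emph{bounded} on a subset of $T\times V$ if $m^{-j-1/2}\Vert\nabla^ju\Vert$ is bounded there as $m\to\infty$, uniformly in $t$, for every $j\ge0$. It is \emph{small} if these quantities tend to zero uniformly. For $u=|\Phi|-m$ we require only $j=0$. A perturbation $\psi$ is \emph{negligible} if, locally, $\nabla\psi$ and $[\Phi,\psi]$ are small and $\Vert\psi\Vert=o(m^{1/2})$.

\begin{definition}\label{fam}
A \emph{$T$-family} on $V$ consists of $(g_t,c_{t,m})$ and a continuous map $t\mapsto S_t$ to a symmetric power of $V$, called the \emph{divisor}, such that:
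\begin{enumerate}
\item[(1)] locally in $T\times V$, the error is small, and $F_A$, $\nabla\Phi$ and $|\Phi|-m$ are bounded;
\item[(2)] near each $(t,x)$ with $x\notin S_t$, the sections $F_A$, $\nabla\Phi$ and $|\Phi|-m$ are small;
\item[(3)] for large $m$, the degree of $\hP$ on a small sphere about a point of $S_t$ is the multiplicity of that point.
\end{enumerate}
\end{definition}

The Sobolev inequality on balls of radius $1/m$ converts these bounds into pointwise ones. In particular, $|\Phi|/m\to1$ away from the divisor, and a negligible perturbation is pointwise $o(m)$. Gauge transformations act on families, however they depend on $m$. Since the metric is part of the data, diffeomorphisms act as well.

\begin{lemma}\label{famlem}
\begin{enumerate}
\item[(1)] Over a compact subset of $V$, every sequence $c_{t_n,m_n}$ with $m_n\to\infty$ has a concentrating subsequence.
\item[(2)] Adding a negligible perturbation to a family gives a family with the same divisor.
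\item[(3)] Monopoles $c_{t,m}\in\Sol(g_t,m)$ whose cores converge as $m\to\infty$, uniformly in $t$, form a family on $M$.
\item[(4)] If a family in $\cC_m$ on $\R^3$ is a fixed abelian solution outside a compact set, then its correction by Lemma~\ref{newton} is defined for large $m$ and is negligible.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Here $h=m+o(m)$. Every rescaled limit is a monopole of finite energy with $|\Phi|-1\in L^6$, so it has mass one. Each limit of positive charge takes energy at least $4\pi m-o(m)$, so there are boundedly many. Now argue as in step (c) of Proposition~\ref{apriori}. The $L^3$-bound follows by interpolating between $L^2$ and $L^\infty$.

(2) The fields $F_A$, $\nabla\Phi$ and $e$ change by terms of the form $\nabla\psi$, $[\Phi,\psi]$ and $[\psi,\psi]$. The $L^6$-bound on $|\Phi|-m$ shows that $\{|\Phi|<m/2\}$ has volume $O(m^{-3})$. Hence $[\psi,\psi]$ is small, by \eqref{br} and $\sup|\psi|=o(m)$.

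(3) The $L^2$-bounds follow from \eqref{green} and Proposition~\ref{apriori}(2),(3). The derivative bounds follow from the elliptic equation for $\nabla\Phi$. The divisor is the limit of the cores, weighted by degree. The weights are positive by concentration.

(4) By (1) and Lemma~\ref{lin}, the family is uniformly regular for large $m$. So $\Vert\psi\Vert_c+|\lambda|=o(m^{1/2})$. Elliptic estimates for \eqref{neweq} on balls of radius $1/m$ show that $\psi$ is pointwise $o(m)$, with the corresponding bounds on its derivatives. Differentiate \eqref{neweq}, apply interior $L^2$-estimates to $\nabla\psi$ on these balls, and sum. Since $F_A$ and $\nabla\Phi$ are bounded, this gives the remaining estimates.
\end{proof}

A \emph{vacuum} is a triple $(g,A,\nu)$, where $\nu$ is a unit section of the adjoint bundle with $\nabla\nu=0$. It defines the family $(A,m\nu)$ with empty divisor. We call a family \emph{standard} near a closed set if, on a neighbourhood of that set, it is given by vacua depending only on $t$. Vacua are the sections of a bundle whose fibre is homotopy equivalent to $S^2$. So a homotopy of vacua near a closed set extends to a homotopy supported in a slightly larger neighbourhood.

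Now let $V$ be the interior of a compact connected oriented $3$-manifold $N$ with nonempty boundary and $b^2(N)=0$. Let $v$ be a vacuum defined outside a compact subset of $V$, and let $k$ be the degree of its unit section.

Let $\cF(V,v)$ be the Kan complex whose $n$-simplices are the $\Delta^n$-families equal to $v$ outside a compact set. We treat it as a space: a map $T\to\cF(V,v)$ is a $T$-family. A condition on the members of a family that is open in $t$ defines a subspace. By subdivision, the union of two such subspaces is their homotopy pushout over their intersection.

\begin{theorem}\label{top}
For every $v$, the space $\cF(V,v)$ is $(k-1)$-connected.
\end{theorem}

Here $(-1)$-connected means nonempty, and every space is $d$-connected for $d\le-2$. We prove the theorem for balls in this section, and in general in the next.

\subsection{Standard Form near a Surface}

\begin{lemma}\label{std}
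Let $Z\subset V$ be a sphere, or the interior of a properly embedded disc or annulus in $N$. In the last two cases, consider only families equal to $v$ at infinity. A family whose divisors avoid $Z$ is homotopic to one that is standard near $Z$.

The homotopy fixes the divisors and is supported arbitrarily close to a compact part of $Z$. It is constant over any closed subset of $T$ where the family is already standard near $Z$. The same holds for a closed collar $Z\times[0,1]$.
\end{lemma}
\begin{proof}
Choose a thin collar $\Omega=Z'\times[-1,1]$ of a compact part $Z'\subset Z$, disjoint from the divisors. We may assume that the family equals $v$ near $\partial_0\Omega=\partial Z'\times[-1,1]$ and beyond it. Each modification below is cut off in the collar direction, after which we pass to a thinner collar. Each is trivial for members that are already standard on $\Omega$.

\step{(1) Reduction to $\mathrm U(1)$.} Add to $A$ the multiple of $[\hP,\nabla\hP]$ that makes $\hP$ parallel, and replace $\Phi$ by $m\hP$. This perturbation is negligible by Definition~\ref{fam}(2).

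\step{(2) The Higgs field.} Fix a large $m_1$, and put $\nu_t=\hP_{t,m_1}$. Divide $[m_1,\infty)$ into intervals on which $\hP_{t,m}$ varies by less than $1$, and rotate along great circles. This gives gauge transformations carrying $\hP_{t,m}$ to $\nu_t$. They are finite products of exponentials, continuous in $(t,m)$. Cutting off and scaling the exponents gives a homotopy through gauge transformations, after which $\Phi=m\nu_t$ on $\Omega$.

\step{(3) The connection.} Now $A_{t,m}=A_{t,m_1}+\alpha\nu_t$, where $\alpha$ is a real $1$-form vanishing near $\partial_0\Omega$, and $d\alpha$ is small. Let $f$ minimize $\Vert\alpha-df\Vert$ among functions vanishing on $\partial_0\Omega$, and put $\alpha'=\alpha-df$. We claim that $\Vert\alpha'\Vert=o(m^{1/2})$.

For a sphere or a disc, $H^1(\Omega,\partial_0\Omega;\R)=0$, and the claim follows from Hodge theory. For an annulus, fix $t_0$. Let $N'\supset\Omega$ be a large compact core of $V$ with $\partial_0\Omega\subset\partial N'$, and let $\Omega^+$ be $N'$ minus small balls about $S_{t_0}$. Then
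\[
H^1(\Omega^+,\partial N';\R)\cong H_2(N;\R)=0 .
\]
For $t$ near $t_0$, perform steps (1) and (2) on $\Omega^+$. The resulting form is exact relative to $\partial N'$, up to an error of norm $o(m^{1/2})$. On $\Omega$, it differs from $\alpha$ by an $m$-independent form and the differential of a function vanishing on $\partial_0\Omega$. The claim follows.

Since $d^*\alpha'=0$, interior estimates show that $\alpha'\nu_t$ is negligible. Near $\partial_0\Omega$ we have $df=-\alpha'$, so we may cut off $f$ there at the cost of a negligible change in $\alpha'$. Remove $df$ by the gauge transformations $\exp(sf\nu_t)$, and remove $\alpha'$ linearly. The result is the vacuum $(g_t,A_{t,m_1},\nu_t)$.
\end{proof}

\subsection{The Ball}

\begin{proposition}\label{ball}
Theorem~\ref{top} holds when $N$ is a ball.
\end{proposition}
\begin{proof}
If $k=0$, then $v$ extends to a vacuum on $V$. Let $k\ge1$, and consider a family over $T=\partial D^{d+1}$ with $-1\le d\le k-1$. We must extend it over the disc. Identify $V$ with $\R^3$ so that the family equals $v$ on $\{|x|\ge1\}$.

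\step{(1) Passing to solutions.} Change $v$ on $\{|x|\ge3\}$ so that, far out, the metric is Euclidean and the configuration is $c_m^\infty$. The error so introduced is bounded independently of $m$. By Lemma~\ref{famlem}(2),(4), a linear homotopy of families joins the given family to a family of monopoles $\tilde c_{t,m}$ with the same divisors. Let $\cK$ be the closed convex hull of the $g_t$ and the Euclidean metric.

\step{(2) Filling at finite mass.} Fix a large $m_1$. By Proposition~\ref{cont}, continue $\tilde c_{t,m_1}$ to the Euclidean metric. The cores move by $O(1/m_1)$. By Theorem~\ref{segal}, the resulting sphere bounds a disc of Euclidean monopoles. Shrink this disc by a dilation of $\R^3$, which increases the mass, until all its cores lie in the unit ball. During the dilation, the cores over its boundary move towards the origin. Altogether, $\tilde c_{t,m_1}$ bounds a disc of monopoles with metrics in $\cK$, masses at least $m_1$, and cores in $\{|x|<5/4\}$.

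\step{(3) Filling at infinite mass.} Continue each point of this disc along its ray to $m=\infty$. Attach the cylinder $T\times[m_1,\infty]$. Over $(t,m')$, take $\tilde c_{t,m}$ for $m\le m'$, and the continuation of $\tilde c_{t,m'}$ for $m\ge m'$. By Proposition~\ref{cont}(2), the cores converge uniformly, and the limit is continuous at $m'=\infty$. So this is a family by Lemma~\ref{famlem}(3). Together with the homotopy in (1), it extends the given family over $D^{d+1}$, with divisors in $\{|x|<3/2\}$.

\step{(4) Restoring the boundary condition.} Apply Lemma~\ref{std} to $Z=\{|x|=2\}$, relative to $T$. The germs along $Z$ define a map from $(D^{d+1},T)$ to the space of vacua near $Z$, sending $T$ to $v$. This space is equivalent to $\Map(S^2,S^2)$, and the map is represented by $\hP|_Z$ at a large fixed mass.

Since $\Phi\ne0$ outside $Z$, we can push $Z$ to infinity. By Proposition~\ref{apriori}(4) and the bound $\sup|\psi|=o(m)$ for the correction, the map is then null-homotopic relative to $T$. Extend this null-homotopy of vacua to a neighbourhood of $Z$. The family now equals $v$ near $Z$. Restrict it to $\{|x|<2\}$ and extend it by the original $v$.
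\end{proof}

\section{Cutting along Surfaces}\label{s:cut}

A map is $d$-connected if its homotopy fibres are $(d-1)$-connected. We use three standard facts.
\begin{itemize}
\item[(H1)] A map from a $(d-1)$-connected space to a $d$-connected space is $d$-connected.
\item[(H2)] If $L\to E$ is $d$-connected and $L'\to E'$ is $d'$-connected, then the map from the homotopy pushout of $L\times E'\leftarrow L\times L'\to E\times L'$ to $E\times E'$ is $(d+d'+1)$-connected.
\item[(H3)] A map of homotopy pushouts that is $d$-connected on the two pieces and $(d-1)$-connected on their intersection is $d$-connected.
\end{itemize}

\subsection{Heights}

Let $Z$ be a disc or an annulus as in Lemma~\ref{std}, with a collar $Z\times[0,1]$. Put $Z_\tau=Z\times\{\tau\}$ and $X=\cF(V,v)$. Suppose that $Z_\tau$ misses the divisor of a point of $X$. For large $m$, the map $\hP:Z_\tau\to S^2$ is prescribed at infinity, so it has a relative degree, which we call the \emph{height} at $\tau$. It is an integer once we choose an origin, and $v$ makes this choice consistently for all $\tau$.

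The difference between two heights is the degree of the divisor between the two cuts. Hence the values of $\tau$ with a given height form an interval.

For a set $I\subset\Z$, let $X_I\subset X$ be the subspace whose members have some height in $I$. This is an open condition, and $X_\Z=X$. Let $\cV_q$ be the space of germs of vacua along $Z_{1/2}$ that equal $v$ at infinity and have height $q$.

\begin{lemma}\label{cutlem}
The subspace of families that are standard near $Z_{1/2}$, with height $q$ there, is weakly equivalent to $X_q$. It fibres over $\cV_q$, and the fibre over $\gamma$ is the space of families on $V\setminus Z_{1/2}$ equal to $\gamma$ and $v$ at infinity.
\end{lemma}
\begin{proof}
Consider a family over a disc in $X_q$ whose boundary lies in the subspace. By convexity, we can choose $\tau(t)\in(0,1)$ continuously, with height $q$ at $\tau(t)$ and $\tau=\frac12$ on the boundary. Move $\tau(t)$ to $\frac12$ by diffeomorphisms in the collar direction, supported in the open collar. We cut them off in the $Z$-direction, in the region where the family equals $v$. Then apply Lemma~\ref{std}. The last assertion holds because homotopies of vacua extend.
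\end{proof}

These deformations preserve the set of heights and change nothing outside the collar. So the lemma also applies to subspaces defined by conditions of those two kinds.

\subsection{Separating Surfaces}

\begin{proposition}\label{sep}
Suppose that $Z$ separates $V$ into $V_1$ and $V_2$, and that Theorem~\ref{top} holds for $V_1$, $V_2$ and $Z\times\R$. Normalize the height to be the degree of the divisor on the side of $V_1$. Then $X_{[i,j]}$ is $(j-i-1)$-connected for $0\le i\le j\le k$. In particular, Theorem~\ref{top} holds for $V$.
\end{proposition}
\begin{proof}
We use induction on $j-i$, for all $V_2$, $v$ and $k$ at once.

Since $k-j\ge0$, we can fix a family of degree $k-j$ on the part of $V$ beyond $Z_1$, standard near $Z_1$. Let $X'\subset X_j$ be the space of families that agree with it near the closure of that part. This is a space of families of degree $j$ on a copy of $V_1$, so it is $(j-1)$-connected. It therefore suffices to show that
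\begin{equation}\label{sepmap}
X'\cap X_{[i,q]}\longrightarrow X_{[i,q]}
\end{equation}
is $(j-i-1)$-connected for $q=j$. We prove this for $q=i,\dots,j$ in turn, using $X_{[i,q]}=X_{[i,q-1]}\cup X_q$.

By Lemma~\ref{cutlem}, $X_q$ is a fibration over $\cV_q$ with fibre $E\times E'$. Here $E$ and $E'$ are the spaces of families on the two sides of $Z_{1/2}$. They are $(q-1)$-connected and $(k-q-1)$-connected, respectively. The subspaces $X_q\cap X_{[i,q-1]}$ and $X_q\cap X'$ are subfibrations with fibres $L\times E'$ and $E\times L'$, and their intersection has fibre $L\times L'$.

The space $L\subset E$ consists of the families with a height in $[i,q-1]$ at some $\tau\in[0,\frac12)$. It is empty if $q=i$. Otherwise it is an increasing union, over the collars $Z\times[0,\frac12-\varepsilon]$, of spaces covered by the induction hypothesis, with $V_2\cong Z\times\R$. So $L$ is $(q-i-2)$-connected, and $L\to E$ is $(q-i-1)$-connected by (H1).

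The space $L'\subset E'$ is a space of families of degree $j-q$ on $Z\times(\frac12,1)$. So $L'\to E'$ is $(j-q-1)$-connected by (H1).

By (H2), applied fibrewise, the homotopy pushout of the two subfibrations maps to $X_q$ by a $(j-i-1)$-connected map. Now \eqref{sepmap} is the composite of a cobase change of the same map for $q-1$ and a cobase change of this one. Hence it is $(j-i-1)$-connected. The last assertion is the case $[i,j]=[0,k]$.
\end{proof}

\subsection{Non-separating Discs}

Let $Z$ be a disc. Let $(V,v)$ and $(V^*,v^*)$ contain a common neighbourhood of the collar $Z\times[0,1]$, in which $v=v^*$ at infinity. Let $P\subset\cF(V,v)\times\cF(V^*,v^*)$ be the space of pairs that agree near the collar. Let $P_I$ be the preimage of $X_I$.

Given vacua along $Z_0$ and $Z_1$ of heights $p\le q$, the \emph{outer space} $O^*$ is the space of families on the complement of the collar in $V^*$ that extend them and $v^*$. We define $O$ in the same way for $V$.

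\begin{lemma}\label{lift}
Let $I$ be an interval. Suppose that $O^*$ is $(d-(q-p)-1)$-connected whenever $p\le q$ lie in $I$. Then $P_I\to X_I$ is $d$-connected.
\end{lemma}
\begin{proof}
By compactness, we may assume that $I=[p,q]$ is finite. We use induction on $r=q-p$. All deformations below are applied to both members of a pair in $P$ at once. They expand a part of the collar onto the whole collar, so they preserve agreement.

If $r=0$, expand a divisor-free neighbourhood of a cut of height $p$ over the whole collar, and apply Lemma~\ref{std}. The map $P_p\to X_p$ becomes a fibration with fibre $O^*$, so it is $d$-connected.

Let $r\ge1$. Then $X_I$ is the union of $X_{[p,q-1]}$ and $X_{[p+1,q]}$. Their intersection is $X_{(p,q)}\cup W$, where $W=X_p\cap X_q$. By (H3) and induction, it suffices to prove that the map is $(d-1)$-connected over this intersection.

As in Lemma~\ref{cutlem}, move cuts of heights $p$ and $q$ to $Z_0$ and $Z_1$, and make the families standard there. Then $W$ becomes a fibration over $\cV_p\times\cV_q$ with fibre $E\times O$, where $E$ is the space of families of degree $r$ on the ball $Z\times(0,1)$. The subspace $W\cap X_{(p,q)}$ has fibre $L\times O$, where $L\subset E$ consists of the families with a height strictly between $p$ and $q$. The preimages of these two spaces in $P$ have the additional factor $O^*$.

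By Proposition~\ref{ball}, $E$ is $(r-1)$-connected. By Proposition~\ref{sep}, applied to a ball and an exhaustion by closed collars, $L$ is $(r-3)$-connected. So $L\to E$ is $(r-2)$-connected. The map from $O^*$ to a point is $(d-r)$-connected.

By (H2), the homotopy pushout of $W\cap X_{(p,q)}$ and the preimage of $W$ maps to $W$ by a $(d-1)$-connected map. The map over $X_{(p,q)}$ is $d$-connected by induction. The map over $X_{(p,q)}\cup W$ is the composite of cobase changes of these two, so it is $(d-1)$-connected.
\end{proof}

\begin{proposition}\label{nonsep}
Let $Z$ be a non-separating disc. If Theorem~\ref{top} holds for $V\setminus Z$, then it holds for $V$.
\end{proposition}
\begin{proof}
Let $k\ge0$, and consider a sphere in $X$ of dimension at most $k-1$. It lies in $X_I$ for some $I=[-b,b]$. Let $V^*$ be the ball obtained by capping off both sides of the collar. Choose $v^*$ so that, for heights $p\le q$, the two caps have degrees $p+b+k$ and $b+k-q$. Then $X^*=\cF(V^*,v^*)$ has degree $2b+2k$, so it is $(k-1)$-connected by Proposition~\ref{ball}.

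For $p,q\in I$, the outer space $O^*$ is a product of two $(k-1)$-connected spaces. By Lemma~\ref{lift}, the sphere lifts to $P$ up to homotopy.

Now exchange the roles of $V$ and $V^*$. The outer space $O$ is a space of families of degree $k-(q-p)$ on a copy of $V\setminus Z$. It is $(k-(q-p)-1)$-connected for all $p\le q$. By Lemma~\ref{lift}, $P\to X^*$ is $k$-connected. Hence $P$ is $(k-1)$-connected. In particular, $X$ is nonempty, and the sphere is null-homotopic in $P$ and therefore in $X$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{top}]
Build $N$ from a ball by attaching $1$-handles and then $2$-handles. There are no $3$-handles, so every intermediate manifold has $b^2=0$. Propositions~\ref{ball} and \ref{nonsep} prove the theorem for all handlebodies, including the solid torus.

A $2$-handle is a ball attached along an annulus $Z$, and $Z\times\R$ is an open solid torus. So Proposition~\ref{sep} applies to each $2$-handle in turn.
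\end{proof}

\subsection{Proof of Theorem~\ref{main}}

\begin{proof}[Proof of Theorem~\ref{main}]
By Proposition~\ref{apriori} and Lemma~\ref{lin}, $d_2$ is surjective at every monopole of large mass. So $\cM_{k,m}$ is a smooth manifold. By Proposition~\ref{cont}(1), the inclusion of $\Sol(g,m)$ into the union of all such spaces over $\cK\times[m_0,\infty)$ is a weak equivalence. It is $\mathcal G_0$-equivariant. This proves (1), apart from nonemptiness, which follows from (2).

For (2), take $m_0$ from Proposition~\ref{cont} with $\cK=\{g\}$, and let $\bar m\ge m_0$. By \eqref{goal}, we must extend any map $T=\partial D^{d+1}\to\Sol(g,\bar m)$, with $-1\le d\le k-1$, over the disc.

\step{(1) Increasing the mass.} Continue the given monopoles to $m=\infty$. By Proposition~\ref{cont}(2) and Lemma~\ref{famlem}(3), we obtain a family $c_{t,m}$ on $M$ whose cores lie in $\{\rho<\rho_1-1\}$ for some $\rho_1$.

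\step{(2) Straightening the end.} On $U=\{\rho\ge\rho_1\}$, add to $A$ the multiple of $[\hP,\nabla\hP]$ that makes $\hP$ parallel. The curvature of the new connection is a closed real $2$-form times $\hP$. By Proposition~\ref{apriori}(2),(3), the difference between this form and the corresponding form for $A_\infty$ decays uniformly in $(t,m)$. Integrating it radially from infinity gives a primitive $\alpha$. Subtract $\alpha\hP$ from the connection, and replace $\Phi$ by $(m+\ell)\hP$.

The total perturbation is negligible, and it is bounded in $\Vert\cdot\Vert_c$ independently of $m$. Cut it off near $\partial U$ and turn it on linearly.

On a smaller end, the result is an abelian configuration with the same curvature and the same $|\Phi|$ as the background. This end is simply connected. So there is a unique gauge transformation over it, tending to $1$ at infinity, that carries the result to $c_m^\infty$. The group of such transformations is weakly contractible, and restriction from $\mathcal G_0$ is a fibration. Hence a homotopy through elements of $\mathcal G_0$ makes the family equal to $c_m^\infty$ on $\{\rho\ge\rho_1+1\}$.

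A last negligible change makes $\Phi=m\nu_\infty$ near $\{\rho=\rho_1+2\}$. The family is now independent of $t$ outside $V=\{\rho<\rho_1+2\}$, and it defines a map $T\to\cF(V,v)$ with $v=(g,A_\infty,\nu_\infty)$.

\step{(3) Filling.} By Theorem~\ref{top}, this map extends over the disc. Extend it to $M$ by the fixed exterior, and attach the homotopies of step (2). We obtain configurations in $\cC_m$, parametrized by a disc, that equal $c_{t,m}$ on its boundary. Their metrics lie in a compact convex set $\cK'$ as in Section~\ref{s:mass}.

Their errors satisfy $\Vert we\Vert=o(m^{1/2})$ uniformly. Every sequence among them with $m\to\infty$ has a concentrating subsequence. This follows from Lemma~\ref{famlem}(1) on compact sets, and from the estimates of step (2) on the end.

\step{(4) Returning to the given mass.} By Lemmas~\ref{lin} and \ref{newton}, at some large mass $m_1$ this disc can be corrected to a disc of monopoles. Its boundary is unchanged, since the error vanishes there. Taking $m_1$ large enough for $\cK'$, use Proposition~\ref{cont} to return all the metrics to $g$.

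Attach the cylinder $c_{t,m}$, $\bar m\le m\le m_1$. This gives a disc of monopoles for $g$, with masses at least $\bar m$, bounded by the original map. Finally, use Proposition~\ref{cont} with $\cK=\{g\}$ to return all the masses to $\bar m$. The boundary stays fixed, and we obtain the required disc in $\Sol(g,\bar m)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
The space $\Map_*(Y,B\SU(2))$ is connected, and its $j$-th homotopy group is $[S^{j-1}\wedge Y,S^3]$. For $j=1$, this is $\Z$ by Hopf's theorem. For $j=2$, since $H^1(Y;\Z)=0$, Steenrod's classification gives an exact sequence
\[
0\to\Z/2\to[S^1\wedge Y,S^3]\to H^2(Y;\Z)\to0,
\]
and $H^2(Y;\Z)\cong H_1(Y;\Z)$. If $Y$ is an integral homology sphere, then $S^1\wedge Y\simeq S^4$, which gives (3).
\end{proof}

\end{document}
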